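\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\co}{\operatorname{co}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\D}{\mathsf D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\w}{\omega}

\title{The spectral gap of the stochastic Ising model\\
with arbitrary boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponential order of the spectral gap of the stochastic
Ising model in a cube of side $l$, in every dimension $d\ge2$, at every
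subcritical temperature, and for arbitrary boundary conditions. The gap is
$\exp(-(\D+o(1))l^{d-1})$, where $\D$ is the critical depth of an explicit
surface energy. For $d=2$ we find the optimal threshold, in terms of wall
free energy, below which a mixed boundary condition forces exponential decay.
As a consequence, in the theorem of Alexander and Yoshida the best inverse
temperature is $\log 2/(2(1-\delta))+o(1)$ as $\delta\uparrow1$, and the best
rate is $2\beta(1-\delta)+O(1)$.
\end{abstract}

\section{Introduction}

\subsection{General background and heuristics}

Below the critical temperature, the spectral gap
$\gap(\Lambda(l),\w,\beta)$ of Glauber dynamics in a box of side $l$ depends
strongly on the boundary condition $\w$. Improving on \cite{HY}, Alexander
and Yoshida \cite{AY} proved the following for $d=2$. If $\delta<1$ and
\begin{equation}\label{mixed}
\Big|\sum_{y\in I}\w_y\Big|\le\delta l\quad
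\text{for every interval $I$ of $l$ consecutive boundary sites,}
\end{equation}
then
\begin{equation}\label{AYbound}
\gap(\Lambda(l),\w,\beta)\le B(\beta,\delta)\,e^{-\beta l/C(\delta)}
\quad\text{for }\beta\ge\beta_0(\delta).
\end{equation}
Their contour argument identifies neither the best $\beta_0$ nor the true
rate. They predicted that a restriction on the temperature is needed, since
at higher temperatures a droplet should be able to leave the corners of the
box without climbing a barrier.

Other work treats particular boundary conditions. For the free one, Thomas
\cite{Th} proved decay exponential in $l^{d-1}$ at low temperature; see
\cite{Su} for an extension in $d\ge3$. For $d=2$ the rate is the surface
tension \cite{Ma,CGMS}. Alexander \cite{Al} obtained exponential decay for
all $\beta>\beta_c$ when a plus boundary is altered near the corners, and
further planar families are studied in \cite{Wa}. For the planar plus
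boundary condition, the inverse gap was shown to be subexponential
\cite{Ma,CGMS}, then quasi-polynomial \cite{LMST}, and recently polynomial
\cite{GG}. We know of no earlier formula for the rate under general boundary
conditions. This paper gives one.

The picture behind the formula is as follows. Macroscopically, a
configuration is a set $A$ in the unit cube, occupied by the minus phase.
Its cost is the surface tension of its interfaces plus the free energy of
its contact with the wall. The boundary condition enters only through a
function $g$ on the wall, the local difference between the wall free
energies of the two phases. The dynamics changes $A$ continuously, so the
relaxation time should be governed by the deepest trap in this landscape.
This is the form of the answer for a fixed finite system as the temperature
goes to zero \cite{HS}. A related picture holds for a polymer near a wall
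\cite{LT}.

There are two obstacles. First, the wall term must be identified when $\w$
has no regularity and no sign. For constant boundary fields, see
\cite{FP,PV,BIV2}. Second, a lower bound on the gap must exclude microscopic
traps that the macroscopic description cannot see. We handle both with one
observation. Two stochastically ordered measures with nearly the same
magnetization can be coupled so as to differ at few sites, and hence at few
sites of some hyperplane. Cutting along that hyperplane is then cheap. The
choice of a good hyperplane is modelled on the minimal section argument of
the Wulff construction \cite{BIV1}.

\subsection{Basic definitions}

Throughout, $d\ge2$ and $\beta>\beta_c$. Constants $C$ depend only on $d$,
$\beta$ and the bounds on the flip rates.

\medskip
\emph{The Gibbs states and the dynamics.}
Put $\Lambda(l)=\{1,\dots,l\}^d$ and $N=l^{d-1}$. A boundary condition
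assigns a value $\w_y\in[-1,1]$ to each site $y\notin\Lambda(l)$ adjacent to
$\Lambda(l)$. The Gibbs state on $\{-1,1\}^{\Lambda(l)}$ is
\[
\mu(\s)\ \propto\ \exp\Big(\beta\sum_{\{x,x'\}\subset\Lambda(l),\,x\sim x'}\s_x\s_{x'}
+\beta\sum_{x\in\Lambda(l),\,y\notin\Lambda(l),\,x\sim y}\s_x\w_y\Big).
\]
Let $\s^x$ be $\s$ flipped at $x$. The flip rates $q(x,\s)$ satisfy detailed
balance and lie between two positive constants independent of $l$ and $\w$.
We set
\[
\cE(f,f)=\tfrac12\sum_{x,\s}\mu(\s)q(x,\s)\big(f(\s^x)-f(\s)\big)^2,\qquad
\gap(\Lambda(l),\w,\beta)=\inf_f\frac{\cE(f,f)}{\Var_\mu f}.
\]

\emph{Surface tension.}
Let $m^*$ be the spontaneous magnetization. Let $\tau$ be the surface
tension, with the factor $\beta$ included. It extends to a norm on
$\mathbb R^d$ with the symmetries of the cube \cite{MMR}, and is the support
function of the Wulff shape $W$. Put
\[
\tau_0=\tau(1,0,\dots,0),\qquad \gamma_*=\tau(1,\dots,1)/d\le\tau_0 .
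\]
By symmetry and convexity $(\gamma_*,\dots,\gamma_*)\in\partial W$, so that
$\tau(n)\ge\gamma_*\|n\|_1$. For $d=2$ the exact solution gives \cite{ABSZ}
\begin{equation}\label{wulff}
\begin{gathered}
W=\{\xi:\cosh\xi_1+\cosh\xi_2\le\sinh2\beta+1/\sinh2\beta\},\\
\tau_0=2\beta-\log\coth\beta,\qquad \gamma_*=\log\sinh2\beta .
\end{gathered}
\end{equation}
Here $\partial W$ is smooth, so the triangle inequality for $\tau$ is strict
for nonparallel vectors.

\medskip
\emph{The wall profile.}
Let $Q=[0,1]^d$, and give the site $x$ the cell $(x-[0,1]^d)/l$. A
\emph{patch} is a half-open dyadic $(d-1)$-cube $I$ in a face of $Q$. For
rational $\theta\in(0,1)$, let $R=R_l(I,\theta)$ be the box of sites whose
cells have their centres in the prism with base $I$ and depth $\theta$. For
$s=\pm$, let $Z^s_R(\w)$ be the partition function in $R$ with boundary
condition $\w$ along the base and $s$ along the other faces. A sequence
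$(\w^l)$ of boundary conditions, indexed by an infinite set of $l$, has
\emph{wall profile} $g\in L^\infty(\partial Q)$ if, for every patch $I$,
\begin{equation}\label{profile}
\lim_{\theta\downarrow0}\ \limsup_{l\to\infty}\
\Big|\frac1N\log\frac{Z_R^+(\w^l)}{Z_R^-(\w^l)}-\int_Ig\Big|=0 .
\end{equation}
This is a local version of the wall free energy of Fr\"ohlich and Pfister
\cite{FP}. We will see that $|g|\le\tau_0$.

\medskip
\emph{The surface energy.}
We consider sets $A\subset Q$ of finite perimeter, modulo null sets, with
the metric $|A\triangle B|$. Let $\partial^*A$ be the reduced boundary in
$\mathbb R^d$, $\nu$ the outer normal, and $T(A)=\partial^*A\cap\partial Q$.
Define
\[
P(A)=\int_{\partial^*A}\tau(\nu),\qquad
F_g(A)=\int_{\partial^*A\setminus\partial Q}\tau(\nu)+\int_{T(A)}g
=P(A)-\int_{T(A)}(\tau_0-g).
\]
The \emph{critical depth} of $F_g$ is
\[
\D(g)=\inf\big\{h\ge0:\ \text{for every $c$, $\{F_g\le c\}$ lies in one
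connected component of $\{F_g\le c+h\}$}\big\}.
\]

\subsection{Statement of main results}

\begin{theorem}\label{main}
Let $d\ge2$ and $\beta>\beta_c$. Every sequence of boundary conditions has a
subsequence with a wall profile. If $(\w^l)$ has wall profile $g$, then
\[
\lim_{l\to\infty}-\frac1{l^{d-1}}\log\gap(\Lambda(l),\w^l,\beta)=\D(g).
\]
\end{theorem}

The next theorem evaluates the critical depth. For $d=2$, a \emph{unit arc}
is an arc of $\partial Q$ of length one; it may go round a corner.

\begin{theorem}\label{depth}
Let $\beta>\beta_c$ and let $g$ be a wall profile.
\begin{itemize}
\item[(a)] For $d\ge2$: $\D(g)>0$ if $\|g\|_\infty<\gamma_*$, and $\D(g)=0$
if $g\ge\gamma_*$ a.e.\ or $g\le-\gamma_*$ a.e.
\item[(b)] If $d=2$ and $g$ is a constant $\gamma$, then
$\D(g)=(y-|\gamma|)_+$, where $y\ge0$ solves
\[
\cosh y+\cosh\gamma=\sinh2\beta+1/\sinh2\beta .
\]
\item[(c)] Let $d=2$, and let $\gamma$ be the maximum of $|\int_Ig|$ over
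unit arcs $I$. Then $\D(g)\ge\tau_0-\gamma-5(\tau_0-\gamma_*)$.
\item[(d)] In the setting of (c), $\D(g)>0$ whenever $\gamma<\gamma_*$.
\end{itemize}
\end{theorem}

Part (d) is the form of the Alexander--Yoshida theorem that holds at all
subcritical temperatures. Its constant is optimal at each temperature, by
(a), because $g\equiv\gamma_*$ is the profile of a constant boundary field.
The equality $\gamma=\gamma_*$ is the corner filling condition of wetting
theory \cite{AM}. Thus the corner mechanism predicted in \cite{AY} gives the
exact threshold.

To return to the original hypothesis, let $d=2$ and $0\le\delta<1$, and put
\[
\kappa(\beta,\delta)=\liminf_{l\to\infty}\ \inf_{\w\text{ satisfying }\eqref{mixed}}
\ -\frac1l\log\gap(\Lambda(l),\w,\beta).
\]

\begin{corollary}\label{cormixed}
For $\beta>\beta_c$,
\begin{gather*}
\kappa(\beta,\delta)>0\ \text{ if }\ e^{2\beta\delta}<\cosh2\beta-1,\qquad
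\kappa(\beta,\delta)=0\ \text{ if }\ e^{2\beta\delta}\ge\cosh2\beta+1,\\
2\beta(1-\delta)-5\log2\ \le\ \kappa(\beta,\delta)\ \le\ 2\beta(1-\delta).
\end{gather*}
\end{corollary}

This contains \eqref{AYbound}. It shows that the infimum of the admissible
$\beta_0(\delta)$ is $\frac{\log2}{2(1-\delta)}+o(1)$ as $\delta\uparrow1$.

\begin{corollary}\label{corrandom}
Let $d\ge2$, $\beta>\beta_c$, and let $\w_y\in[-1,1]$, $y\in\mathbb Z^d$, be
i.i.d.\ with mean $m$. There is a constant $\gamma$, with
$|\gamma-2\beta m|\le2\beta-\tau_0$, such that almost surely
$-l^{1-d}\log\gap(\Lambda(l),\w,\beta)\to\D(\gamma)$. The limit is positive if
and only if $|\gamma|<\gamma_*$. For a symmetric law it is $\D(0)>0$, as for
the free boundary condition, and $\D(0)=\tau_0$ when $d=2$. For $\w\equiv1$
it is zero.
\end{corollary}

Two things are left open. When $\D(g)=0$ we prove only that the gap is
$e^{-o(l^{d-1})}$, which for the planar plus boundary condition is much
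weaker than \cite{GG}. Also, we do not decide whether $\kappa(\beta,\delta)>0$
when $e^{2\beta\delta}$ lies between $\cosh2\beta-1$ and $\cosh2\beta+1$.
Theorem \ref{main} applies there, but we have not determined which profiles
\eqref{mixed} allows.

\section{Preliminaries for the proof of Theorem 1.1}

\subsection{Known facts}

\emph{Monotonicity.}
We use the FKG inequality, which holds with arbitrary external fields.
Raising the field or the boundary condition raises the measure
stochastically, and so does conditioning on an increasing event. Ordered
measures have a coupling in which the configurations are ordered.

\medskip
\emph{Finite energy.}
Allow an extra weight $\exp(\sum h_x\s_x)$ with $|h_x|\le1$. Flipping one
spin changes the probability of a configuration, or of its restriction to a
set of sites, by a factor at most $C_1=e^{4d\beta+2}$. Fix a nondecreasing
function $\chi$, with $\chi(t)\to0$ as $t\downarrow0$, such that
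\begin{equation}\label{chi}
\sum_{i\le tn}\binom niC_1^i\le e^{\chi(t)n}\qquad\text{for all }n,t .
\end{equation}

\emph{Canonical paths.}
Suppose that $V\subset\Lambda(l)$ can be ordered so that at most $w$ bonds
join any initial segment to the rest of $V$. Then for the Gibbs state in
$V$, with any boundary condition,
\begin{equation}\label{canon}
\Var f\le C|V|e^{4\beta w}\,\cE(f,f).
\end{equation}
This is the bound of the Jerrum--Sinclair method; see \cite{Sch,Ma,BKMP}.

\medskip
\emph{Sets of finite perimeter} \cite{AFP}.
The functional $P$ is lower semicontinuous with compact sublevel sets. It is
submodular, that is, $P(A\cup B)+P(A\cap B)\le P(A)+P(B)$. The trace of
$1_A$ on $\partial Q$ is $1_{T(A)}$, and $T$ commutes with unions and
intersections. Hence $F_g$ is submodular too.

\medskip
\emph{Large deviations.}
Let $X$ be the unit ball of $L^\infty(Q)$ with the weak$^*$ topology. It is
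compact and metrizable. We regard $\s$ as the element of $X$ equal to $\s_x$
on the cell of $x$. Put
\[
u_A=1-2\cdot1_A,\qquad v_A=m^*u_A,\qquad \phi_A(v)=m^*-\int_Qu_Av .
\]
The function $\phi_A$ is continuous on $X$, and
$\phi_A(v_B)=2m^*|A\triangle B|$. So on the functions $v_A$ the topology of
$X$ agrees with the metric $|A\triangle B|$, and we identify $A$ with $v_A$.
Our main input is the following theorem.

\begin{quote}
For $d\ge2$ and $\beta>\beta_c$, the Gibbs states $\mu^+$ with $\w\equiv1$
satisfy a large deviation principle on $X$ with speed $N$. The rate function
is $P(A)$ at $v_A$, for $A$ of finite perimeter, and $+\infty$ elsewhere.
\end{quote}

For $d\ge3$ this is due to Cerf and Pisztora \cite{CP}, whose two conditions
on $\beta$ hold for all $\beta>\beta_c$ by \cite{Bo1,Bo2}. For accounts that
include $d=2$, see \cite{BIV1,Ce}.

\subsection{Wall profiles}

For $R=R_l(I,\theta)$ and $s=\pm$, put
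$\psi^s_l(I,\theta)=N^{-1}\log\big(Z^s_R(\w^l)/Z^s_R(s)\big)$.
Since $Z_R^+(+)=Z_R^-(-)$, the normalized logarithm in \eqref{profile} is
$\psi_l^+-\psi_l^-$. The lateral faces of $R$ carry $O(\theta N)$ bonds, so
the definition of surface tension \cite{MMR} gives
\begin{equation}\label{tau0}
\frac1N\log\frac{Z^+_R(+)}{Z_R^+(-)}
=\frac1N\log\frac{Z^-_R(-)}{Z_R^-(+)}=\tau_0|I|+O(\theta)+o(1).
\end{equation}

\begin{lemma}\label{walls}
\begin{itemize}
\item[(a)] Every sequence $(\w^l)$ has a subsequence along which
$\lim_{\theta\downarrow0}\lim_l\psi_l^\pm(I,\theta)=\int_Iw^\pm$ for all
patches $I$, with $w^\pm$ bounded. This subsequence has profile $w^+-w^-$.
\item[(b)] If $(\w^l)$ has profile $g$, then $|g|\le\tau_0$, and for every
patch $I$,
\[
\limsup_l\Big|\int_Ig-\frac{2\beta}N\sum_{y\text{ along }I}\w^l_y\Big|
\le(2\beta-\tau_0)|I| .
\]
\item[(c)] An i.i.d.\ boundary condition almost surely has a constant,
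nonrandom profile, which vanishes if the law is symmetric.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mu_R^+$ be the plus state in $R$. Let
$V_I=\beta\sum(\w_y-1)\s_x$, summed over the bonds $xy$ through the base.
Then $N\psi^+=\log\mu_R^+(e^{V_I})$, and $V_I$ is decreasing in $\s$.
Replacing $\w$ by $-\w$ turns $\psi^+$ into $\psi^-$.

(a) By monotonicity, $\psi^\pm_l$ is nondecreasing in $\theta$. It is
bounded in absolute value by $2\beta|I|+o(1)$, and is additive under dyadic
subdivision of $I$ up to $O(\theta)$. Choose a diagonal subsequence along
which the limits in $l$ exist, and let $\theta\downarrow0$. The resulting
set functions are additive and bounded by $2\beta|I|$, so they have bounded
densities.

(b) The ratio $Z_R^+(\w)/Z_R^-(\w)$ is nondecreasing in $\w$, so
\eqref{tau0} gives $|g|\le\tau_0$. Next,
\[
N\psi^+=\beta\sum(\w_y-1)+\log\mu_R^+\big(e^{\beta\sum(1-\w_y)(1-\s_x)}\big).
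\]
The last term is nonnegative and is largest when $\w\equiv-1$. In that case
it equals $N((2\beta-\tau_0)|I|+O(\theta)+o(1))$, by \eqref{tau0}. Now
subtract the same identity for $-\w$.

(c) By FKG, $\mathbb E\log\mu_R^+(e^{V_I})$ is superadditive in the base of
$R$ and nondecreasing in its depth. Its value per base site is bounded, and
therefore converges as all sides of $R$ tend to infinity. Changing one
$\w_y$ changes $N\psi^+$ by at most $2\beta$. The bounded differences
inequality and the Borel--Cantelli lemma give almost sure convergence. The
same argument applies to $-\w$.
\end{proof}

In particular a constant field $\w\equiv t$ has a constant profile. It is
Lipschitz in $t$ and runs from $0$ to $\tau_0$ as $t$ runs from $0$ to $1$.

\subsection{Reduction of Theorem 1.1 to three lemmas}

The first lemma concerns equilibrium.

\begin{lemma}\label{ldp}
If $(\w^l)$ has profile $g$, then the Gibbs states satisfy a large deviation
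principle on $X$ with speed $N$. The rate function $J$ equals
$F_g(A)-\min F_g$ at $v_A$ and $+\infty$ elsewhere. In particular $F_g$ is
lower semicontinuous with compact sublevel sets.
\end{lemma}

For an event $\Gamma$, let $\partial\Gamma$ be the set of $\s$ such that, for
some $x$, exactly one of $\s,\s^x$ is in $\Gamma$. The second lemma is a
Cheeger inequality without the usual square.

\begin{lemma}\label{cheeger}
For all $l$ and $\w$ there is an increasing or decreasing event $\Gamma$
with $0<\mu(\Gamma)\le\frac12$ and
$\mu(\partial\Gamma)\le Cl^d\gap(\Lambda(l),\w,\beta)\,\mu(\Gamma)$.
\end{lemma}

The third says that a bottleneck cannot be crossed by changing a small
fraction of the spins.

\begin{lemma}\label{hamming}
For each $\e>0$ there are $\eta>0$ and $C_\e$ such that the following hold
for all large $l$, all $\w$ and all events $\Gamma$.
\begin{itemize}
\item[(a)] If $\mu(\Gamma)>e^{\e N}\mu(\partial\Gamma)$, then
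$\mu(\Gamma)\ge e^{-C_\e N}$.
\item[(b)] There is an event $\cN$ with
$\mu(\cN)\le e^{\e N}\mu(\partial\Gamma)$ such that, whenever $\s\in\Gamma$
and $\s'\notin\Gamma$ differ at no more than $\eta l^d$ sites, one of them
lies in $\cN$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion is Lemma \ref{walls}(a). Write $\cK_c=\{J\le c\}$ and
$\D=\D(g)$.

\medskip
\emph{Step 1: the upper bound on the gap.}
Testing with a single spin gives $\gap\le C$, which suffices if $\D=0$.
Otherwise let $0<h<\D$, and fix $A_*$ with $J(A_*)=0$. There are $c$ and
$A\in\cK_c$ such that $A$ and $A_*$ lie in different components of
$\cK_{c+h}$. As this set is compact, it splits into compact sets
$\cK'\ni A$ and $\cK''\ni A_*$, at distance $3r>0$ in a metric for $X$. Let
$\Gamma=\{\s:\dist(\s,\cK')<3r/2\}$. A spin flip moves $\s$ by $o(1)$,
uniformly. So for large $l$, $\partial\Gamma$ lies in the closed set
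$\{r\le\dist(\cdot,\cK')\le2r\}$, which misses $\cK_{c+h}$. By Lemma
\ref{ldp},
\[
\gap\le\frac{Cl^d\mu(\partial\Gamma)}{\mu(\Gamma)\mu(\Gamma^c)}
\le\frac{e^{-(c+h-o(1))N}}{e^{-(c+o(1))N}e^{-o(N)}}=e^{-(h-o(1))N}.
\]

\emph{Step 2: locating a bottleneck.}
For the lower bound, suppose that $\gap\le e^{-hN}$ along a subsequence,
where $h=\D+4\e$ and $\e>0$. Take the events $\Gamma_l$ of Lemma
\ref{cheeger}. By Lemma \ref{hamming}(a), we may pass to a subsequence with
$\mu(\Gamma_l)=e^{-(a+o(1))N}$ for some finite $a\ge0$. Lemma
\ref{hamming}(b) gives $\eta$ and events $\cN_l$ with
\begin{equation}\label{Nsmall}
\mu(\cN_l)\le e^{-(a+\D+3\e-o(1))N}.
\end{equation}

Call a sequence of events $\Xi_l$ \emph{$c$-likely at $v$} if
$\liminf N^{-1}\log\mu(\Xi_l\cap U)\ge-c$ for every neighbourhood $U$ of $v$.
This forces $J(v)\le c$. Conversely, the whole space is $c$-likely at $v$
when $J(v)\le c$. We may assume that $\mu(\cdot\,|\,\Gamma_l)$ and
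$\mu(\cdot\,|\,\Gamma_l^c)$ converge weakly as measures on $X$. Choosing
points in the supports of the limits, we find $A$ and $B$ such that
$\Gamma_l$ is $a$-likely at $A$ and $\Gamma^c_l$ is $0$-likely at $B$.

Put $c=a+\D+\e$. Since $A,B\in\cK_a$, they lie in one component of $\cK_c$.
So there are $A=A_0,A_1,\dots,A_n=B$ in $\cK_c$ with
$|A_i\triangle A_{i+1}|\le\eta/2$. Submodularity gives
$J(A_i\cap A_{i+1})\le2c$.

\medskip
\emph{Step 3: tilted measures.}
Put $M=4(2c+1)/\eta$. For a set $E$ of finite perimeter, let
\begin{equation}\label{tilt}
\pi_E(\s)\ \propto\ e^{-MN\phi_E(\s)}\mu(\s).
\end{equation}
This is an Ising measure whose extra field at $x$ is $M/l$ times the average
of $u_E$ over the cell of $x$. Suppose that $\Xi_l$ is $c'$-likely at $E$,
and let $\pi=\pi_E(\cdot\,|\,\Xi_l)$. The normalizing constant
$\mu(e^{-MN\phi_E};\Xi_l)$ is at least $e^{-(c'+o(1))N}$. By the upper bound
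in Varadhan's lemma, $\pi$ concentrates on every neighbourhood of
$\{J+M\phi_E\le c'\}$. That set consists of functions $v_{E'}$ with
$2m^*|E\triangle E'|\le c'/M$. Hence, with $\pi$-probability tending to one,
\begin{equation}\label{conc}
\Big|\int_Q(\s-v_E)\Big|\le\frac{c'+1}M\qquad\text{and}\qquad
\phi_E(\s)\ge-\frac\e M .
\end{equation}
Where the second inequality holds, $d\pi/d\mu\le e^{(c'+\e+o(1))N}$. If
$c'\le c$, it follows from \eqref{Nsmall} that $\pi(\cN_l)\to0$.

\medskip
\emph{Step 4: the contradiction.}
Consider the list of measures
\[
\pi_A(\cdot\,|\,\Gamma_l),\quad\pi_{A_0},\quad\pi_{A_1},\quad\dots,\quad
\pi_{A_n},\quad\pi_B(\cdot\,|\,\Gamma_l^c).
\]
Each gives vanishing probability to $\cN_l$, by Step 3. We claim that
consecutive ones can be coupled so that, with probability tending to one,
the configurations differ at no more than $\eta l^d$ sites.

Ordered configurations $\s\le\s'$ differ at exactly
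$\frac12l^d\int(\s'-\s)$ sites. The first two measures are stochastically
ordered, because $\Gamma_l$ is monotone, and so are the last two. For these
pairs the claim follows from \eqref{conc}. The measures $\pi_{A_i}$ and
$\pi_{A_{i+1}}$ are both dominated by $\pi_{A_i\cap A_{i+1}}$. Join the two
ordered couplings along their common marginal. By \eqref{conc} with $c'=2c$,
the fraction of disagreements is, with probability tending to one, at most
$|A_i\triangle A_{i+1}|+2(2c+1)/M\le\eta$. This proves the claim.

By Lemma \ref{hamming}(b), the probability of $\Gamma_l$ changes by $o(1)$
from each measure in the list to the next. But it starts at $1$, it ends at
$0$, and $n$ does not depend on $l$. This is a contradiction.
\end{proof}

\section{Proof of Lemmas \ref{ldp}--\ref{hamming}}

\subsection{Screening of the wall}

Let $R$ be a box with $r$ layers of $b$ sites, and with free lateral
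boundary. Give it boundary condition $\zeta$ on top and $\xi$ along the
base, and an extra weight $e^{h\sum\s_x}$. Call the partition function
$Y^\zeta_h(\xi)$. For a given $\w$, put
\[
\rho_h^\zeta=Y_h^\zeta(\w)/Y_h^\zeta(+).
\]
This is the expectation of a decreasing function of the base layer.
Therefore it is nonincreasing in $h$ and in $\zeta$. Also $\rho_h^+$ is
nondecreasing, and $\rho_h^-$ is nonincreasing, in the depth $r$. The next
lemma shows that a weak field hides the top from the base.

\begin{lemma}\label{screen}
If $0<|h|\le1$, there is $h'$ between $0$ and $h$ with
$\rho^-_{h'}\le4\exp\big(2\chi(8\beta/(|h|r))\,b\big)\,\rho^+_{h'}$.
\end{lemma}

\begin{proof}
The function $t\mapsto\log(Y_t^+(+)/Y_t^-(\w))$ is bounded in absolute value
by $4\beta b$. So its derivative is at most $8\beta b/|h|$ at some $h'$
between $0$ and $h$. This derivative is twice the expected number of
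disagreements in an ordered coupling of the two measures. Hence there is a
layer $S$ on which, with probability at least $\frac12$, there are at most
$k=8\beta b/(|h|r)$ disagreements.

Work at field $h'$, and let $\alpha^{\zeta,\xi}$ be the marginal on $S$. The
coupling gives a pair $(a,a')$ probability at most
$\sqrt{\alpha^{-,\w}(a)\alpha^{+,+}(a')}$. Sum over the pairs differing at no
more than $k$ sites. Finite energy and \eqref{chi} give
\[
\tfrac12\le e^{\chi(k/b)b}\sum_a\sqrt{\alpha^{-,\w}(a)\,\alpha^{+,+}(a)} .
\]
By the Markov property, $Y^\zeta(\xi)\alpha^{\zeta,\xi}(a)$ is a function of
$(\zeta,a)$ times a function of $(\xi,a)$. Therefore
$\alpha^{-,\w}\alpha^{+,+}=(\rho^+/\rho^-)\,\alpha^{-,+}\alpha^{+,\w}$.
By the Cauchy--Schwarz inequality, the last sum is at most
$\sqrt{\rho^+/\rho^-}$.
\end{proof}

\subsection{Proof of Lemma \ref{ldp}}

\emph{Step 1: a formula for the rate function.}
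We have $d\mu/d\mu^+=e^V/\mu^+(e^V)$, where $V=\beta\sum(\w_y-1)\s_x$ is
summed over all boundary bonds. Since $X$ is compact, every subsequence has
a further subsequence along which a large deviation principle holds, with
some rate function $J$ \cite[Section 4.1]{DZ}. It is enough to identify $J$.
We may also assume that Lemma \ref{walls}(a) holds, with $w^+-w^-=g$, and
that $N^{-1}\log\mu^+(e^V)$ converges to some $c_0$.

Because $|V|\le CN$, the function $J$ is finite exactly at the $v_A$ with
$A$ of finite perimeter. Fix such an $A$. Define $\pi^+_{A,M}$ by
\eqref{tilt}, with $\mu^+$ in place of $\mu$ and with $M$ now arbitrary. Put
\[
\Psi_l(M)=\frac1N\log\pi^+_{A,M}(e^V)
=\frac1N\log\frac{\mu^+(e^V)\,\mu(e^{-MN\phi_A})}{\mu^+(e^{-MN\phi_A})}.
\]
By lower semicontinuity, $\inf_B(J(B)+2Mm^*|A\triangle B|)\uparrow J(A)$ as
$M\to\infty$, and likewise for $P$. Varadhan's lemma thus gives
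\begin{equation}\label{laplace}
\lim_{M\to\infty}\lim_l\Psi_l(M)=c_0-J(A)+P(A).
\end{equation}

\emph{Step 2: cutting the boundary layer.}
Fix $K$ and $n$. Take $\theta$ small and $M=K/\theta$. For each patch $I$ of
side $2^{-n}$, let $u_I=\pm1$ be the majority value on $I$ of the trace of
$u_A$. Put $\e_n=\sum_I\int_I|\operatorname{tr}u_A-u_I|$. Then $\e_n\to0$ as
$n\to\infty$. We make three changes.
\begin{itemize}
\item[(i)] Discard the patches whose closures meet another face of $Q$, and
delete their terms from $V$. This changes $\Psi_l$ by at most $C2^{-n}+o(1)$.
For small $\theta$, the remaining boxes $R_l(I,\theta)$ are disjoint, and
the layer above each of them meets none of them.
\item[(ii)] Remove the bonds through the lateral faces of these boxes. This
changes $\Psi_l$ by at most $C2^n\theta+o(1)$.
\item[(iii)] In $R_l(I,\theta)$, replace the extra field by the constant
$h=u_IM/l$. This changes $\Psi_l$ by at most
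$2K\sum_I\theta^{-1}\int_{I\times[0,\theta]}|u_A-u_I|+o(1)$, where
$I\times[0,\theta]$ denotes the prism. By the trace theorem, the sum tends to
at most $\e_n$ as $\theta\downarrow0$.
\end{itemize}
Now condition on the spins outside the boxes. The expectation of $e^V$
becomes a product of factors $\rho_h^\zeta$, one for each box, with
$|h|r=K+o(1)$.

\medskip
\emph{Step 3: a single box.}
We show the macroscopic depth as an argument of $\rho$. For large $l$, the
factor in Lemma \ref{screen} is at most $L=4\exp(2\chi(9\beta/K)b)$. In a box
of depth $\theta^2$, removing the field changes $\log\rho$ by at most
$3K\theta b$. If $u_I=1$, monotonicity and Lemma \ref{screen} give
\[
e^{-3K\theta b}\rho_0^+(\theta^2)\le\rho_h^+(\theta^2)\le\rho_h^\zeta(\theta)
\le\rho_{h'}^-(\theta)\le L\rho_{h'}^+(\theta)\le L\rho_0^+(\theta).
\]
If $u_I=-1$, they give
\[
e^{3K\theta b}\rho_0^-(\theta^2)\ge\rho_h^-(\theta^2)\ge\rho_h^\zeta(\theta)
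\ge\rho_{h'}^+(\theta)\ge L^{-1}\rho_{h'}^-(\theta)\ge L^{-1}\rho_0^-(\theta).
\]
Let $l\to\infty$ and then $\theta\downarrow0$. Lateral boundary conditions
contribute only $O(\theta)$. So $N^{-1}\log\rho_0^+$ tends to $\int_Iw^+$,
and by \eqref{tau0}, $N^{-1}\log\rho_0^-$ tends to $\int_I(w^-+\tau_0)$.
These limits hold for both depths $\theta$ and $\theta^2$.

Since $M=K/\theta\to\infty$, we conclude that the limit in \eqref{laplace}
is within $C(2^{-n}+(K+1)\e_n+\chi(9\beta/K))$ of
\[
\int_{\partial Q\setminus T(A)}w^++\int_{T(A)}(w^-+\tau_0)
=\int_{\partial Q}w^++\int_{T(A)}(\tau_0-g).
\]
Let $n\to\infty$, and then $K\to\infty$. It follows that $J(A)-F_g(A)$ does
not depend on $A$. The constant is fixed by $\min J=0$. \qed

\subsection{Proof of Lemma \ref{cheeger}}

Changing the rates changes the gap by a bounded factor, so we use the
heat-bath rates. Their semigroup $S(t)$ preserves increasing functions. As in
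\cite{Na}, the gap $\lambda$ then has an increasing eigenfunction $f$.
Indeed, increasing functions span all functions, so some increasing $f_0$ of
mean zero has a nonzero projection $f$ on the eigenspace, and
$f=\lim_{t\to\infty}e^{\lambda t}S(t)f_0$.

Let $m$ be a median of $f$. Since $\mu(f)=0$, we have
$\mu(|f|)\le2\mu(|f-m|)$. For each site $x$,
\[
\sum_{\s:\,\s_x=-1}\mu(\s)q(x,\s)\,|f(\s^x)-f(\s)|
=\cE(f,1_{\{\s_x=1\}})=\lambda\,\mu(f1_{\{\s_x=1\}})\le\lambda\,\mu(|f-m|).
\]
Sum over $x$ and decompose both sides into level sets:
\[
\int\cE(1_{\{f>t\}},1_{\{f>t\}})\,dt
\le l^d\lambda\Big(\int_m^\infty\mu(f>t)\,dt+\int_{-\infty}^m\mu(f\le t)\,dt\Big).
\]
So some nonempty $\Gamma$, of the form $\{f>t\}$ with $t>m$ or $\{f\le t\}$
with $t<m$, satisfies $\cE(1_\Gamma,1_\Gamma)\le l^d\lambda\mu(\Gamma)$. This
event is monotone and has probability at most $\frac12$. Finally,
$\mu(\partial\Gamma)\le C\cE(1_\Gamma,1_\Gamma)$. \qed

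\subsection{Proof of Lemma \ref{hamming}}

Let $\vartheta\in(0,1)$ be small and $k=\lceil\vartheta l\rceil$. For
$j=1,\dots,k$, put $S_j=\{x\in\Lambda(l):x_1\equiv j\bmod k\}$, so that
$|S_j|\le2N/\vartheta$. The complement of $S_j$ is a union of slabs of
thickness less than $k$. Order it slab by slab, and lexicographically within
each slab with $x_1$ least significant. Then \eqref{canon} applies with
$w\le C\vartheta N$.

Let $p_j=\mu(\Gamma\,|\,\s_{S_j})$ and $\Gamma_j=\{p_j>\frac12\}$. Applying
\eqref{canon} conditionally on $\s_{S_j}$, we get
\[
\mu(\Gamma\triangle\Gamma_j)=\mu\big(\min(p_j,1-p_j)\big)
\le2\mu\big(p_j(1-p_j)\big)\le Cl^{2d}e^{C\vartheta N}\mu(\partial\Gamma).
\]
Fix $\vartheta$ so that, for large $l$, the set
$\cN^j=(\Gamma\triangle\Gamma_j)\cup\partial\Gamma$ has probability at most
$e^{\e N/2}\mu(\partial\Gamma)$.

Under the hypothesis of (a), $\Gamma_j$ cannot be empty. Every configuration
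on $S_j$ has probability at least $e^{-C|S_j|}$. Hence
$\mu(\Gamma)\ge\frac12e^{-CN/\vartheta}$, which proves (a).

For (b), let $\cN$ consist of the configurations obtained from a member of
some $\cN^j$ by flipping at most $\eta N/\vartheta$ spins of $S_j$. By finite
energy and \eqref{chi}, $\mu(\cN)\le e^{\e N}\mu(\partial\Gamma)$ if $\eta$ is
small and $l$ is large.

Let $\s\in\Gamma$ and $\s'\notin\Gamma$ differ at no more than $\eta l^d$
sites, and suppose that $\s'\notin\cN$. The $S_j$ partition $\Lambda(l)$, so
one of them contains at most $\eta N/\vartheta$ disagreements. Let $\s''$
equal $\s'$ on this $S_j$ and $\s$ elsewhere. Since $\s'\notin\cN^j$, we have
$\s'\notin\Gamma_j$, and hence $\s''\notin\Gamma_j$. If $\s''\in\Gamma$, then
$\s''\in\cN^j$. If not, a shortest path of flips from $\s$ to $\s''$ meets
$\partial\Gamma\subset\cN^j$. In both cases $\s\in\cN$. \qed

\section{Proof of Theorem \ref{depth} and the corollaries}

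\subsection{Sweeping and slicing: parts (a) and (b)}

Since $F_g(Q\setminus B)=F_g(Q)+F_{-g}(B)$, we have $\D(-g)=\D(g)$. Call a
connected family of sets containing $\emptyset$ and $Q$ a \emph{passage}.
Taking $c=\max(F_g(\emptyset),F_g(Q))$ in the definition of $\D$ gives
\begin{equation}\label{passage}
\D(g)\ge h\quad\text{if $F_g(Q)\ge0$ and $\sup F_{-g}\ge h$ on every passage.}
\end{equation}
Replacing $g$ by $-g$, we can always arrange that $F_g(Q)\ge0$.

\medskip
\emph{Upper bounds.}
Suppose that $g\ge\gamma\ge0$. Let $\xi\in\partial W$ have nonnegative
coordinates, and choose a unit vector $n$ with $\xi\cdot n=\tau(n)$. Given
$A$, put $A_t=A\cap\{x\cdot n>t\}$. Apply the divergence theorem to the
constant field $\xi$ on $A\setminus A_t$, and use
$|\xi\cdot\nu|\le\tau(\nu)$. For almost every $t$ this gives
\[
F_g(A_t)-F_g(A)\le-\int_{T(A\setminus A_t)}(\xi\cdot\nu+g)
\le\sum_{i=1}^d(\xi_i-\gamma)_+ .
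\]
By lower semicontinuity the bound holds for all $t$. The sets $A_t$ join $A$
continuously to $\emptyset$, so $\D(g)\le\sum_i(\xi_i-\gamma)_+$. The choice
$\xi=(\gamma_*,\dots,\gamma_*)$ proves the second assertion of (a). The
choice $\xi=(y,\gamma)$ proves the upper bound in (b).

\medskip
\emph{Lower bounds.}
Let $P_1(B)=\int_{\partial^*B\setminus\partial Q}\|\nu\|_1$. Almost every
axis-parallel segment $\ell$ across $Q$ meets $B$ in finitely many intervals.
Let $j(\ell)$ be the number of their endpoints interior to $\ell$, and let
$e(\ell)$ be the number of ends of $\ell$ that they contain. The integral of
$j$ over the segments in direction $i$ is
$\int_{\partial^*B\setminus\partial Q}|\nu_i|$. The integral of $e$ over all
the segments is $|T(B)|$. Moreover $j\ge e$ unless $\ell$ is \emph{full},
that is, contained in $B$.

In each direction the full segments have measure at most $|B|$. So if
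$\gamma=\|g\|_\infty<\gamma_*$,
\[
F_{-g}(B)\ge\gamma_*P_1(B)-\gamma|T(B)|\ge(\gamma_*-\gamma)P_1(B)-2d\gamma|B| .
\]
The relative isoperimetric inequality gives $P_1(B)\ge|B|^{1-1/d}/C$ for
$|B|\le\frac12$. Hence $F_{-g}$ has a positive lower bound on the sets of
some small fixed volume. Every passage contains a set of that volume, and
\eqref{passage} completes the proof of (a).

For (b) we may assume $0\le\gamma<\gamma_*$, so that $y>\gamma$. For small
$\e>0$, put
\[
G(B)=\e^{-1}\int(|B\cap\ell|-1+\e)_+\,d\ell,
\]
the integral being over all rows and columns. This function is continuous,
with $G(\emptyset)=0$ and $G(Q)=2$. So every passage contains a set $B$ with
$G(B)=\e$. For this set the full segments have measure at most $\e$. Also a
positive measure of segments, say rows, have $|B\cap\ell|>1-\e$, so the
empty columns have measure at most $\e$.

Since $(\pm\gamma,\pm y)\in W$, we have
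$\tau(\nu)\ge\gamma|\nu_1|+y|\nu_2|$. Thus a row contributes at least
$\gamma(j-e)$ to $F_{-g}(B)$, and a column at least $yj-\gamma e$. A full
segment contributes $-2\gamma$, and every other contribution is nonnegative.
A column that is neither full nor empty contributes at least $y-\gamma$.
Therefore $F_{-g}(B)\ge(y-\gamma)(1-2\e)-2\gamma\e$. Let $\e\downarrow0$ and
use \eqref{passage}. \qed

\subsection{Crossing components: part (c)}

The argument is a macroscopic version of the contour estimates in \cite{AY}.
Put $E(B)=P_1(B)-\tau_0^{-1}\int_{T(B)}g$. Since $|g|\le\tau_0$, we have
$F_{-g}\ge\gamma_*E-4(\tau_0-\gamma_*)$. Also
$\gamma_*(1-\gamma/\tau_0)\ge\tau_0-\gamma-(\tau_0-\gamma_*)$. By
\eqref{passage}, it is enough to show that if $E\le c$ on a passage, then
$c\ge1-\gamma/\tau_0$.

\medskip
\emph{Step 1: local moves.}
Fix $\e>0$. Take a finite chain in the passage from $\emptyset$ to $Q$, with
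steps of size at most $\e^2$. Polygons are dense with convergence of $P_1$
and of traces. So we may replace the members of the chain by closed
polygonal sets with $E\le c+\e$, the steps now being at most $2\e^2$.

Let $B,B'$ be consecutive. By averaging, there is a square grid of mesh
$\e$, containing no interior edge of $B$ or $B'$, which meets $B\triangle B'$
in length at most $4\e$. Change $B$ into $B'$ one grid cell at a time,
starting with the cells whose contribution to $E$ decreases. Every
intermediate set has $E\le\max(E(B),E(B'))+4\e\le c+5\e$.

\medskip
\emph{Step 2: the first crossing.}
Call a connected set \emph{crossing} if it meets two opposite sides of $Q$.
Let $f=1-g/\tau_0$. Then $0\le f\le2$, and $\int_If\ge1-\gamma/\tau_0$ for
every unit arc $I$.

Let $K$ be a non-crossing component of a polygonal set. If $K$ misses the
top side, a column that meets $K$ contributes to $E(K)$ at least the value of
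$f$ at its foot. Indeed, either the foot is in $K$ and $j\ge1$, or $j\ge2$.
The other sides are similar. Choose a horizontal and a vertical side, each
opposite to a side that $K$ misses. Then $E(K)$ is at least the integral of
$f$ over the projections of $K$ on the two chosen sides. In particular
$E(K)\ge0$.

In the refined chain, let $B$ be the set just before the first one with a
crossing component, say from left to right. Let $R$ be the cell changed at
that step, and fix $(a,b)\in R$. Unless $R$ touches the left side, a
component $K_1$ of $B$ joins the left side to $R$. Define $K_2$ similarly on
the right. These components are distinct.

Suppose that one of them is absent, or that the same horizontal side can be
chosen for both. Then their projections cover that side except for length
$\e$. Otherwise one of them, say $K_1$, meets the bottom and the other meets
the top. Then their projections contain an arc of length at least
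$a+b-2\e$ round the lower left corner, and an arc of length at least
$2-a-b-2\e$ round the upper right corner. In every case the projections
cover a unit arc except for length $2\e$. As $E$ is additive over components,
\[
c+5\e\ge E(B)\ge1-\gamma/\tau_0-4\e .
\]
Let $\e\downarrow0$. \qed

\subsection{Shrinking convex sets: part (d)}

Write $F=F_g$ and suppose that $\D(g)=0$. We will find a unit arc $I$ with
$|\int_Ig|\ge\gamma_*$. A decreasing intersection of compact connected sets
is connected, so every sublevel set of $F$ is connected. Replacing $g$ by
$-g$ if necessary, we may assume that $F$ has a minimizer $A_*$ with
$|A_*|\le\frac12$.

\medskip
\emph{Step 1: a decreasing family.}
Let $\cG$ be the family of sets $A$ such that $F(A)\le F(A')$ whenever
$A\subset A'\subset Q$. It contains $Q$. If $A_n\in\cG$ converge to
$A\subset A'$, then submodularity gives $F(A_n\cap A')\le F(A')$, so
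$F(A)\le F(A')$. Thus $\cG$ is closed. It is compact because $F\le F(Q)$ on
$\cG$.

Let $A\in\cG$ with $|A|>\frac12$, and let $\e>0$. The connected set
$\{F\le F(A)\}$ contains $A$ and $A_*$. So it contains a set $B$ with
$0<|A\setminus B|\le\e$. Then
\[
F(A\cap B)\le F(B)+F(A)-F(A\cup B)\le F(A).
\]
Hence the minimum of $F$ over the sets between $A\cap B$ and $A$ is attained
at some $A'\ne A$. For $A''\supset A'$,
\[
F(A'')\ge F(A''\cap A)+F(A''\cup A)-F(A)\ge F(A').
\]
Thus $A'\in\cG$, $A'\subset A$ and $0<|A\setminus A'|\le\e$.

Start from $Q$ and repeat this step, each time choosing among the sets with
these three properties one of least area. Two consecutive steps remove area
more than $\e$, so we reach area at most $\frac12$ in finitely many steps.
Now let $\e\downarrow0$. Compactness and a diagonal argument give a
decreasing family $A_t\in\cG$, $0\le t\le\frac12$, with $|A_t|=1-t$. By the
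definition of $\cG$, whenever $A_t\subset A'\subset Q$,
\begin{equation}\label{outward}
P(A_t)\le P(A')-\int_{T(A')\setminus T(A_t)}(\tau_0-g)\le P(A').
\end{equation}

\emph{Step 2: the sets $A_t$ are convex.}
We use the following results of \cite{ACMM}. A set of finite perimeter is
the union of countably many indecomposable components, over which $P$ is
additive. Each indecomposable subset, and in particular each convex subset,
lies in one component. If $A'\subset A$ and
$P(A')+P(A\setminus A')\le P(A)$, then $A'$ is a union of components. The
boundary of an indecomposable planar set $K$ consists of an outer
rectifiable Jordan curve and the boundaries of holes. With the strict
triangle inequality for $\tau$, the last fact gives $P(\co K)<P(K)$ unless
$K$ is convex.

If $K$ is a component of $A_t$, then \eqref{outward} gives
\[
P(A_t\setminus K)+P(K)=P(A_t)\le P(A_t\cup\co K)\le P(A_t\setminus K)+P(\co K).
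\]
So every component is convex. Suppose that $A_t$ has two components $K$ and
$K'$. For $s\le t$, let $K_s$ be the component of $A_s$ containing $K$. Put
$s_0=\sup\{s:K'\subset K_s\}$. The set $\co(K\cup K')$ lies in $A_s$ for
$s<s_0$, and hence in $A_{s_0}$. Therefore $K'\subset K_{s_0}$ and $s_0<t$.

As $s\downarrow s_0$, the sets $K_s$ increase to a set $K^*$ that contains
$K$ and is disjoint from $K'$. By \eqref{outward},
$P(K_s)+P(A_s\setminus K_s)=P(A_s)\le P(A_{s_0})$. Lower semicontinuity gives
$P(K^*)+P(A_{s_0}\setminus K^*)\le P(A_{s_0})$. So $K^*$ is a union of
components of $A_{s_0}$, which is impossible since $K\cup K'\subset K_{s_0}$.

\medskip
\emph{Step 3: the first unit arc to be uncovered.}
Take the $A_t$ to be closed convex sets, and put $Z_t=A_t\cap\partial Q$.
Parametrize $\partial Q$ periodically by arc length. Let $t_*$ be the largest
$t$ such that $Z_t$ meets every closed unit arc. It exists because
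$A_t=\bigcap_{s<t}A_s$. Write $Z=Z_{t_*}$. The arcs complementary to $Z$ have
length at most one. So $Q\setminus\co Z$ consists of at most four corner
triangles, each of area at most $\frac18$.

We claim that some $p\in Z$ satisfies $(p,p+1)\cap Z_t=\emptyset$ for all
$t>t_*$, and also for $t=t_*$ if $t_*=\frac12$. If $t_*=\frac12$, the area
bound forces $Z$ to be the set of midpoints of the sides, and the claim is
clear. Otherwise, for each $t>t_*$ take a closed unit arc that misses $Z_t$.
Slide it backwards until its initial point $p_t$ lies in $Z$. Then
$(p_t,p_t+1)$ misses $Z_t$. Any limit point $p$ of the $p_t$ as
$t\downarrow t_*$ has the required property.

Let $I=[p,p+1]$, $L_0=\co Z$ and $L_1=\co(Z\cup I)$. Apply \eqref{outward}
with $A'=A_{t_*}\cup L_1$, and let $t\downarrow t_*$ (or take $t=t_*$ if
$t_*=\frac12$). We get
\[
\tau_0-\int_Ig\le P(A_{t_*}\cup L_1)-P(A_{t_*})
\le P(L_1)-P(A_{t_*}\cap L_1)\le P(L_1)-P(L_0).
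\]
The last step uses the monotonicity of $P$ on convex sets.

Let $\lambda(x,x')$ be the $\tau$-length of the chord joining the boundary
points $x$ and $x'$. Let $z$ be the last point of $Z$ in $[p,p+1]$, and $z'$
the first point of $Z$ in $[p+1,\infty)$. Then $z\le p+1\le z'\le z+1$. The
boundaries of $L_0$ and $L_1$ differ only between $p$ and $z'$. There,
$\partial L_1$ has $\tau$-length $\tau_0+\lambda(p+1,z')$, while
$\partial L_0$ passes through $z$. Hence
\[
\int_Ig\ge\lambda(p,z)+\lambda(z,z')-\lambda(p+1,z').
\]
The chords $[z,z']$ and $[p+1,z+1]$ intersect, so the triangle inequality
gives
\[
\lambda(z,z')+\lambda(p+1,z+1)\ge\lambda(z,z+1)+\lambda(p+1,z').
\]
A quarter turn of $Q$ adds one to the parameter and preserves $\tau$. So
$\lambda(p+1,z+1)=\lambda(p,z)$, and therefore $\int_Ig\ge\lambda(z,z+1)$.
The chord of a unit arc has $\ell^1$-length one. Thus
$\int_Ig\ge\gamma_*$. \qed

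\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cormixed}]
Choose boundary conditions that attain the lower limit defining $\kappa$, and
pass to a subsequence with a profile $g$. By Theorem \ref{main},
$\kappa=\D(g)$. By Lemma \ref{walls}(b) and \eqref{wulff}, after
approximating arcs by unions of patches,
\[
\Big|\int_Ig\Big|\le2\beta\delta+\log\coth\beta\quad\text{for every unit arc }I.
\]
The right side is less than $\gamma_*=\log\sinh2\beta$ exactly when
$e^{2\beta\delta}<\cosh2\beta-1$. In that case $\kappa>0$, by Theorem
\ref{depth}(d). With $x=e^{-2\beta}<\sqrt2-1$, we have
$\tau_0-\gamma_*=\log2-2\log(1+x)$ and $\coth\beta=(1+x)/(1-x)$. So Theorem
\ref{depth}(c) gives
\[
\kappa\ge2\beta(1-\delta)-5\log2+2\log\big((1+x)^4(1-x)\big)
\ge2\beta(1-\delta)-5\log2 .
\]

For the upper bounds take $\w\equiv\delta$. By Lemma \ref{walls}, its profile
is a constant $\gamma\ge2\beta\delta-\log\coth\beta$. Theorem \ref{depth}(b)
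gives $\kappa\le\tau_0-\gamma\le2\beta(1-\delta)$. If
$e^{2\beta\delta}\ge\cosh2\beta+1$, then $\gamma\ge\gamma_*$, and $\kappa=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corrandom}]
Lemma \ref{walls}(c) gives the constant profile $\gamma$. Lemma
\ref{walls}(b) and the law of large numbers give the bound on
$|\gamma-2\beta m|$. For $\w\equiv1$ we have $\gamma=\tau_0\ge\gamma_*$, by
\eqref{tau0}. The remaining assertions follow from Theorem \ref{main} and
Theorem \ref{depth}(a),(b).
\end{proof}

\end{document}
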